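\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\KL}{KL}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmu}{\widehat\mu}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}

\title{Gaussian Constants for Mean Estimators via Matrix Shrinkage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cat\~ao, Resende and Orenstein proved that downweighting points far from an independent base estimate gives sub-Gaussian mean estimators on $\R$, up to a constant factor. We replace their scalar scaling factor by a matrix. For every distribution on $\R^d$ with finite covariance $\Sigma$, the resulting estimator has error at most $\sqrt{2\|\Sigma\|\ln(1/\delta)/n}+C\sqrt{\tr(\Sigma)/n}$ with probability $1-\delta$, up to a factor $1+O(\ln(1/\delta)/n)$. The constant $2$ is optimal. The estimator needs neither knowledge of $\Sigma$ nor sample splitting, and it tolerates adversarial contamination. A variant has error $(1+o(1))\sqrt{\tr(\Sigma)/n}$ once the effective rank of $\Sigma$ is much larger than $\ln(1/\delta)$. Together, these results show that both constants studied by Gupta, Hopkins and Price take their Gaussian values.
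\end{abstract}

\section{Introduction}

Consider independent observations $X_{1:n}=(X_1,\dots,X_n)$ from a distribution $P$ on $\R^d$ with mean $\mu$ and covariance $\Sigma$. Write
\[
\sigma^2=\|\Sigma\|,\qquad T=\tr(\Sigma),\qquad r=T/\sigma^2 ,
\]
so that $r$ is the effective rank. When $P$ is Gaussian, the error of the empirical mean is, with probability $1-\delta$, at most
\begin{equation}\label{eq:gauss}
\sqrt{\frac Tn}+\sigma\sqrt{\frac{2\ln(1/\delta)}n}.
\end{equation}
Other estimators achieve a constant multiple of \eqref{eq:gauss} for every $P$ with finite covariance \cite{LM}. We ask whether this multiple can be $1$.

Our starting point is the family of shrinkage estimators studied by Cat\~ao, Resende and Orenstein \cite{CRO}. From a base estimate $\kappa$, a level $\eta$ and a non-increasing function $w$, they form
\begin{equation}\label{eq:scalar}
\hmu=\kappa+\frac1n\sum_{i=1}^n w_i(X_i-\kappa),\qquad w_i=w(\widehat\alpha\|X_i-\kappa\|),\qquad \sum_{i=1}^n(1-w_i)=\eta .
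\end{equation}
Suppose that a fraction $\eps$ of the sample is contaminated, that $P$ has no atoms, and that $\kappa$ is independent of the sample and within $R$ of $\mu$. For $d=1$ and finite variance, their main result \cite[Theorem 3.1]{CRO} bounds the error by $C_w(\sigma+R)\sqrt{\ln(4/\delta)/n+\eps}$. Their multivariate bound \cite[Theorem 6.1]{CRO} has $\sqrt T$ in place of $\sigma$.

We keep the form of \eqref{eq:scalar}, take $w(t)=(1+t^2)^{-1}$, and let the data choose the norm as well as the scale. The weights become
\begin{equation}\label{eq:matrix}
w_i=\frac1{1+(X_i-\kappa)^\top M(X_i-\kappa)},
\end{equation}
where $M\succeq0$ solves a convex--concave saddle-point problem. For $d=1$ this is exactly one of the estimators \eqref{eq:scalar}.

\subsection{Main results}

\subsubsection{The optimal deviation constant in every dimension}

\begin{theorem}[Main result --- informal statement]\label{thm:informal}
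Take $\eta=\frac13\ln\frac1\delta+\frac32\eps n$ and the weights \eqref{eq:matrix}. With probability at least $1-\delta$, simultaneously for all base estimates $\kappa$ and all $\eps$-contaminations,
\[
\|\hmu-\mu\|\le\sigma\sqrt{\frac{2\ln(1/\delta)}n+9\eps}+C\sqrt{\frac Tn}+C\|\kappa-\mu\|\sqrt{\frac\eta n},
\]
where $C$ is an absolute constant.
\end{theorem}

Compared with \cite{CRO}, the leading constant is the optimal one, the trace no longer multiplies $\ln(1/\delta)$ or $\eps$, and neither independence nor the absence of atoms is assumed. Since the bound is uniform in $\kappa$, the estimator can be iterated on the same data, which removes the last term. For $\eps=0$ and $r\le c\ln(1/\delta)$, the precise statement then yields \eqref{eq:gauss} itself, up to a factor $1+O(\ln(1/\delta)/n)$. See Section~\ref{sec:main}.

\subsubsection{The optimal trace constant}

\begin{theorem}[Large effective rank --- informal statement]
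Let $\eps=0$ and $\ln(1/\delta)=o(\min\{r,n\})$. With a data-driven level $\eta$, the same estimator has error at most $(1+o(1))\sqrt{T/n}$ with probability at least $1-\delta$.
\end{theorem}

Consequently, for $n\gg\ln(1/\delta)$, the minimax error over all distributions with $\Sigma\preceq I_d$ is asymptotically that of the Gaussian model whenever $d/\ln(1/\delta)$ tends to $0$ or to $\infty$ (Section~\ref{sec:rank}). We do not obtain the sharp constant for general $r\asymp\ln(1/\delta)$.

\subsubsection{General shrinkage functions}

The main theorem of \cite{CRO} also covers other functions $w$ and other moment assumptions on $\R$. Section~\ref{sec:general} shows that, in this generality, its independence assumption and one of its error terms can be dropped, and that atoms only require a tie-breaking rule.

\subsection{Related works}

On the line, Catoni \cite{Cat} attained the constant $\sqrt2$ with known variance; van Parys and Zwart \cite{PZ} give exact exponents for known moment classes. Lee and Valiant \cite{LV1} attained $\sqrt2+o(1)$ with unknown variance, using \eqref{eq:scalar} with $w(t)=(1-t^2)_+$. The level $\frac13\ln\frac1\delta$ is due to them. The robustness of their estimator is studied in \cite{LMSV}.

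In $\R^d$, the rate \eqref{eq:gauss} was reached up to constants in \cite{LM}, and in polynomial time in \cite{Hop}. Spectral reweighting \cite{DKK,DKP,ORT} achieves it, again up to constants, under contamination. The two works closest to ours concern the constants. Lee and Valiant \cite{LV2} obtained $(1+o(1))\sqrt{T/n}$ when $r\gg\ln^2(1/\delta)$; we need only $r\gg\ln(1/\delta)$. Gupta, Hopkins and Price \cite{GHP} define $c_\delta$ and $c_d$ as the best multiples of \eqref{eq:gauss} when $d\ll\ln(1/\delta)$ and $d\gg\ln(1/\delta)$, respectively. Combining one-dimensional estimates bounds both by Jung's constant $\sqrt{2d/(d+1)}$. With $\sigma$ known, they improve this bound on $c_\delta$ by a small constant factor. Our results give $c_\delta=c_d=1$ with $\sigma$ unknown. The recent preprint \cite{Scale} appears to treat related questions, and it cites a work titled \emph{Optimal sub-Gaussian mean estimation in low dimensions}. We could not consult the statements of either, so an overlap in low dimension is possible.

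Several tools are borrowed. PAC-Bayesian bounds with Gaussian perturbations follow Catoni and Giulini \cite{CG}. Gaussian rounding of a positive semidefinite matrix appears in \cite{DL}. Weights of the form \eqref{eq:matrix} are familiar from empirical likelihood \cite{Owen}. The case $u=0$ of Lemma~\ref{lem:key} is an inequality of Delyon \cite{Del}.

\section{Preliminaries}

\subsection{Notation and setup}

We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_F$ for the Frobenius norm. The letters $c,C$ denote positive absolute constants that may change from line to line. The set $\sA(X_{1:n},\eps)$ consists of all samples $X^\eps_{1:n}$ that differ from $X_{1:n}$ in at most $\eps n$ positions. An index $i$ is \emph{clean} if $X_i^\eps=X_i$. We put $U=X-\mu$ for $X\sim P$, and $U_i=X_i-\mu$.

Fix $\kappa\in\R^d$ and $\eta>0$, and let $Y_i=X_i^\eps-\kappa$. Suppose first that more than $\eta$ of the $Y_i$ are nonzero. Let $(\widehat a,\widehat N)$ be a saddle point of
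\begin{equation}\label{eq:saddle}
\min_{a\in\R}\ \max_{N\succeq0,\ \tr N=1}\ \Big\{\sum_{i=1}^n\ln\big(1+e^aY_i^\top NY_i\big)-\eta a\Big\},
\end{equation}
and set $M=e^{\widehat a}\widehat N$, $u_i=Y_i^\top MY_i$ and $w_i=(1+u_i)^{-1}$. Otherwise we are in the \emph{degenerate case}, and we set $w_i=\mathbf 1_{Y_i=0}$. In both cases define
\[
\hmu_\eta(\kappa)=\kappa+\frac1n\sum_{i=1}^nw_iY_i,\qquad \tau=\Big\|\frac1n\sum_{i=1}^nw_iY_iY_i^\top\Big\|.
\]
In the degenerate case, $\tau=0$ and $\sum_i(1-w_i)\le\eta$. The next lemma describes the other case.

\begin{lemma}\label{lem:saddle}
In the non-degenerate case a saddle point exists, the weights do not depend on its choice, and
\[
\sum_{i=1}^n(1-w_i)=\eta=n\tau\tr M .
\]
\end{lemma}

\subsection{Assumptions}

In Sections~\ref{sec:main} and~\ref{sec:rank}, the only assumption on $P$ is that $0<T<\infty$. Throughout, $\delta\in(0,1/2]$, except in Section~\ref{sec:general}, where any $\delta\in(0,1)$ is allowed.

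\section{Concentration of matrix shrinkage estimators}\label{sec:main}

\begin{theorem}[Concentration with the Gaussian constant]\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $\eta\ge\frac13\ln\frac1\delta+\frac32\eps n$. With probability at least $1-\delta$, for all $\kappa\in\R^d$ and all $X^\eps_{1:n}\in\sA(X_{1:n},\eps)$,
\begin{equation}\label{eq:main}
\|\hmu_\eta(\kappa)-\mu\|^2\le\frac{\sigma^2}n\Big[6\eta+C_0\,r\ln\Big(e+\frac\eta r\Big)\Big]+C_0\,\frac\eta n\,\|\kappa-\mu\|^2 .
\end{equation}
\end{theorem}

Since $\ln(e+x)\le1+\sqrt x$, the bracket is at most $(\sqrt{6\eta}+C\sqrt r)^2$. This gives Theorem~\ref{thm:informal}. Iterating gives an estimator whose only inputs are the sample, $\delta$ and $\eps$.

\begin{corollary}[No base estimate]\label{cor:iter}
Let $\eta=\frac13\ln\frac2\delta+\frac32\eps n$, and assume $\eta\le cn$ for a small enough $c$. Let $\kappa_0$ be the coordinatewise median of $X^\eps_{1:n}$, let $\kappa_{j+1}=\hmu_\eta(\kappa_j)$, and put $\mu^\star=\kappa_{\lceil\log_2n\rceil}$. With probability at least $1-\delta$, for all $X^\eps_{1:n}\in\sA(X_{1:n},\eps)$,
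\[
\|\mu^\star-\mu\|^2\le\Big(1+C\frac\eta n\Big)\frac{\sigma^2}n\Big[2\ln\frac1\delta+9\eps n+Cr\ln\Big(e+\frac\eta r\Big)\Big].
\]
\end{corollary}

If $\eps=0$ and $r\le c\ln(1/\delta)$, the last term in the bracket is at most $2\sqrt{2r\ln(1/\delta)}$. The error is then at most $1+C\ln(1/\delta)/n$ times \eqref{eq:gauss}.

\begin{remark}[Optimality]\label{rem:opt}
Let $q_{d,\delta}$ be the $(1-\delta)$-quantile of $\chi^2_d$. In the model $N(\mu,\sigma^2I_d)$, no estimator can guarantee an error below $\sigma\sqrt{q_{d,\delta}/n}$ with probability $1-\delta$ for every $\mu$. This is the classical minimaxity of the empirical mean, a consequence of Anderson's lemma \cite{And}. As $d\to\infty$ and $\ln(1/\delta)/d\to\infty$,
\[
q_{d,\delta}=2\ln\frac1\delta+(1+o(1))\,d\ln\frac{\ln(1/\delta)}d .
\]
Thus, for $\eps=0$, the leading constant is optimal and the second term has the optimal order.
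\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}}

The proof combines a pointwise inequality with a uniform deviation bound. Both are proved in Appendix~\ref{app:proofs}. For an integer $k\ge3$, let $\zeta$ have the law $\chi^2_k/k$, and define
\[
F(t,u)=\E\ln\Big(1+t+\frac{t^2}3+u\zeta\Big),\qquad \psi(\beta)=3-\frac{(3-\beta)^2}2 .
\]
Since $1+t+t^2/3\ge1/4$, we have $F\ge-\ln4$ for $u\ge0$.

\begin{lemma}[Pointwise inequality]\label{lem:key}
There is an absolute constant $k$ such that, for all $t\in\R$ and $u,\beta\ge0$, with $w=(1+u)^{-1}$,
\[
w\Big(t-\frac{t^2}6\Big)+(1-w)\psi(\beta)\le F(t,\beta^2u).
\]
\end{lemma}

We fix this $k$ from now on. Taking $\beta=0$, and a limit for $w=0$, gives
\begin{equation}\label{eq:beta0}
w\Big(t-\frac{t^2}6\Big)-\frac32(1-w)\le\ln\Big(1+t+\frac{t^2}3\Big)\qquad\text{for all }t\in\R,\ w\in[0,1].
\end{equation}

The next lemma is uniform over matrices $B$. It therefore lets us use the covariance bound in the directions selected by $M$, and not only in the direction of the error.

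\begin{lemma}[Uniform deviation bound]\label{lem:unif}
Fix $\eta>0$ and put
\[
v_\kappa=\Big(1+\frac r\eta\Big)\sigma^2+2\|\kappa-\mu\|^2,\qquad \Gamma=\frac{k+1}2\Big[r\ln\Big(1+\frac\eta r\Big)+\ln2\Big].
\]
With probability at least $1-\delta$, for all $\kappa,\theta\in\R^d$ and all $B\succeq0$,
\[
\sum_{i=1}^nF\big(\langle\theta,X_i-\kappa\rangle,\,(X_i-\kappa)^\top B(X_i-\kappa)\big)\le n\langle\theta,\mu-\kappa\rangle+nv_\kappa\Big(\frac{\|\theta\|^2}3+\tr B\Big)+\Gamma+\ln\frac1\delta .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Work on the event of Lemma~\ref{lem:unif}. Fix $\kappa$ and a contaminated sample, and write $v=v_\kappa$ and $\hmu=\hmu_\eta(\kappa)$. Since $\eta\ge\frac13\ln2$ and $r\ge1$,
\begin{equation}\label{eq:Gamma}
\Gamma\le C\min\{\eta,\ r\ln(e+\eta/r)\}.
\end{equation}

\emph{Step 1: $\tau\le Cv$.} We may assume the non-degenerate case. For $b>0$, concavity and monotonicity give $F(0,bu)\ge\min\{u,1\}\,\E\ln(1+b\zeta)$. Also $\min\{u_i,1\}\ge1-w_i$, and the sum of $1-w_i$ over clean indices is at least $\eta-\eps n\ge\eta/3$. Apply Lemma~\ref{lem:unif} with $\theta=0$ and $B=bM$, and use $\tr M=\eta/(n\tau)$:
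\[
\frac\eta3\,\E\ln(1+b\zeta)\le\frac{bv\eta}\tau+C\eta .
\]
Choose an absolute constant $b$ with $\frac13\E\ln(1+b\zeta)\ge C+1$. Then $\tau\le bv$.

\emph{Step 2: the error.} Let $\theta\in\R^d$, and put
\[
t_i=\langle\theta,Y_i\rangle,\qquad \beta=\frac{3\tau}{\tau+2v},\qquad h_i=w_i\Big(t_i-\frac{t_i^2}6\Big)+(1-w_i)\psi(\beta).
\]
Consider first the non-degenerate case. Let $F_i$ be the $i$-th summand of Lemma~\ref{lem:unif} with $B=\beta^2M$. For a clean index, $h_i\le F_i$ by Lemma~\ref{lem:key}. For any other index, $h_i\le3\le F_i+3+\ln4\le F_i+\frac92$. Since $\ln\frac1\delta+\frac92\eps n\le3\eta$, we obtain
\[
\sum_ih_i\le n\langle\theta,\mu-\kappa\rangle+\frac{nv\|\theta\|^2}3+\frac{\beta^2v\eta}\tau+\Gamma+3\eta .
\]
On the other hand, by the definition of $\tau$ and Lemma~\ref{lem:saddle},
\[
\sum_ih_i\ge n\langle\theta,\hmu-\kappa\rangle-\frac{n\tau\|\theta\|^2}6+\eta\psi(\beta).
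\]
Our choice of $\beta$ gives
\[
3-\psi(\beta)+\frac{\beta^2v}\tau=\frac{18v^2+9\tau v}{(\tau+2v)^2}=\frac{9v}{\tau+2v}.
\]
Hence
\begin{equation}\label{eq:linear}
n\langle\theta,\hmu-\mu\rangle\le\frac{n(\tau+2v)}6\|\theta\|^2+\frac{9\eta v}{\tau+2v}+\Gamma .
\end{equation}
In the degenerate case $\tau=\beta=0$. The same argument with $B=0$, inequality \eqref{eq:beta0} and $\sum_i(1-w_i)\le\eta$ again gives \eqref{eq:linear}.

Now take $\theta=3(\hmu-\mu)/(\tau+2v)$. The quantity $\tau$ cancels from the leading term, and Step 1 handles the rest:
\[
n\|\hmu-\mu\|^2\le6\eta v+\tfrac23(\tau+2v)\Gamma\le v(6\eta+C\Gamma).
\]
By \eqref{eq:Gamma}, the right side is at most $\sigma^2(6\eta+C\Gamma)+C\eta\big(\sigma^2r/\eta+2\|\kappa-\mu\|^2\big)$. A second use of \eqref{eq:Gamma} gives \eqref{eq:main}.
\end{proof}

\section{Large effective rank}\label{sec:rank}

To obtain the constant $1$ in front of $\sqrt{T/n}$, we select the level from the data. For an integer $J$, put
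\[
\ell=\ln\frac{J+3}\delta+\eps n,\qquad \eta_j=2^jJ\ell\quad(1\le j\le J).
\]
Let $\tau_j$ be the value of $\tau$ at level $\eta_j$, and let $\hat\jmath$ minimize $\eta_j\tau_j$. Define $\widetilde\mu(\kappa)=\hmu_{\eta_{\hat\jmath}}(\kappa)$.

\begin{theorem}[Concentration with the optimal trace constant]\label{thm:rank}
There is an absolute constant $J_0$ such that the following holds for $J\ge J_0$ and $R\ge0$. With probability at least $1-\delta$, for all $\kappa$ with $\|\kappa-\mu\|\le R$ and all $X^\eps_{1:n}\in\sA(X_{1:n},\eps)$,
\[
\|\widetilde\mu(\kappa)-\mu\|\le\Big(1+\frac C{\sqrt J}\Big)\sqrt{\frac Tn}+C\sqrt{\frac{(\sigma^2+R^2)\,\eta_J}n}.
\]
\end{theorem}

\begin{corollary}\label{cor:minimax}
Let $\eps=0$, and consider any sequence of problems with $\ln(1/\delta)/n\to0$.
\begin{enumerate}
\item[(a)] Suppose $r/\ln(1/\delta)\to\infty$, and let $J\to\infty$ so slowly that $\eta_J=o(\min\{r,n\})$. Run $\mu^\star$ and $\widetilde\mu$ with failure probability $\delta/2$ each. Then $\|\widetilde\mu(\mu^\star)-\mu\|\le(1+o(1))\sqrt{T/n}$ with probability at least $1-\delta$.
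\item[(b)] Let $\mathfrak R$ be the smallest error that an estimator can guarantee with probability $1-\delta$ for all $P$ with $\Sigma\preceq I_d$. If $d/\ln(1/\delta)$ tends to $0$ or to $\infty$, then $\mathfrak R=(1+o(1))\sqrt{q_{d,\delta}/n}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:iter}, we may take $R^2=C(T+\sigma^2\ln(1/\delta))/n$ in Theorem~\ref{thm:rank}. In (a), this gives $(\sigma^2+R^2)\eta_J=o(T)$, which proves the claim.

The lower bound in (b) is Remark~\ref{rem:opt}. For the upper bound, use $\sigma\le1$ and $T\le d$. If $d/\ln(1/\delta)\to0$, Corollary~\ref{cor:iter} gives $n\mathfrak R^2\le(2+o(1))\ln(1/\delta)$, while $q_{d,\delta}\ge q_{1,\delta}=(2-o(1))\ln(1/\delta)$. If $d/\ln(1/\delta)\to\infty$, argue as in (a) with $\eta_J=o(\min\{d,n\})$. This gives $n\mathfrak R^2\le(1+o(1))d$, while $q_{d,\delta}\ge(1-o(1))d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}

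Step 1 above only gives $\eta\tau\le C(T+\eta(\sigma^2+R^2))$. The following lemma, proved in Appendix~\ref{app:proofs}, lets us replace $T$ by $T/J$ at one of the $J$ levels. Put $\Omega(\gamma)=\E\min\{\gamma\|U\|^2,1\}^2$.

\begin{lemma}\label{lem:omega}
There is an absolute constant $C_1\ge1$ such that, for each $\gamma,L>0$, with probability at least $1-e^{-L}$, for all $M\succeq0$,
\[
\sum_{i=1}^n\min\{U_i^\top MU_i,1\}\le C_1\big[(n\sigma^2+\gamma^{-1})\tr M+n\Omega(\gamma)+L\big].
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Put $L=\ln\frac{J+3}\delta$ and $\sE=T/J+\eta_J(\sigma^2+R^2)$. We use $J+3$ events, each failing with probability at most $e^{-L}$. None of them depends on $\kappa$ or on the contamination.

\emph{Step 1: $\eta_{\hat\jmath}\tau_{\hat\jmath}\le C\sE$.} Let $\gamma_j=J\eta_j/(32C_1nT)$. These numbers double with $j$. Splitting the sum according to whether $\gamma_jx\le1$ shows that $\sum_j\min\{\gamma_jx,1\}^2/\gamma_j\le4x$ for $x\ge0$. Hence $\sum_j\Omega(\gamma_j)/\gamma_j\le4T$, and some deterministic $j$ satisfies $n\Omega(\gamma_j)\le\eta_j/(8C_1)$.

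Apply Lemma~\ref{lem:omega} with this $\gamma_j$. If $\tau_j=0$ there is nothing to prove. Otherwise, let $M$ be the matrix at level $\eta_j$. For clean $i$ we have $1-w_i\le2\min\{U_i^\top MU_i,1\}+2R^2\tr M$. Therefore
\[
\eta_j\le\eps n+2C_1L+\frac{\eta_j}4+C\Big(\sigma^2+R^2+\frac1{n\gamma_j}\Big)\frac{\eta_j}{\tau_j}.
\]
For $J\ge4C_1$, the first two terms add up to at most $\eta_j/4$. So $\tau_j\le C(\sigma^2+R^2+1/(n\gamma_j))$ and $\eta_j\tau_j\le C\sE$. The claim follows from the definition of $\hat\jmath$.

From now on, $\eta,\tau,w_i$ refer to the selected level. Let $w_i'=w_i$ for clean indices and $w_i'=0$ for the others. Put $h=\sum_i(1-w_i')$ and $V=\frac1n\sum_iw_i'U_iU_i^\top$. Then
\begin{equation}\label{eq:V}
h\le2\eta,\qquad \sigma^2\le\sE/\eta,\qquad\|V\|\le2\tau+2R^2\le C\sE/\eta .
\end{equation}

\emph{Step 2: the trace of $V$.} Let $b=nT/(J\ell)$, so that $n\mathbb P[\|U\|^2>b]\le J\ell$. Lemma~\ref{lem:scalar} provides two events on which
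\[
\#\{i:\|U_i\|^2>b\}\le3J\ell\le2\eta,\qquad \frac1n\sum_i\min\{\|U_i\|^2,b\}\le T\Big(1+\frac2{\sqrt J}\Big).
\]
Each index satisfies $w_i'\|U_i\|^2/n\le\|V\|$. Using this for the indices with $\|U_i\|^2>b$, we get
\begin{equation}\label{eq:trV}
\tr V\le T+2\sqrt{T\sE}+C\sE .
\end{equation}

\emph{Step 3: the clean part.} For each $j$, put $\lambda_j=\eta_j/\sqrt{n\sE}$ and $\gamma_j'=\lambda_j/\sqrt{n(T+\sE)}$. Apply Lemma~\ref{lem:pac} to
\[
f(\vartheta,U)=\ln\big(1+\langle\vartheta,U\rangle+\langle\vartheta,U\rangle^2/3\big)-\vartheta^\top\Sigma\vartheta/3 ,
\]
with prior $N(0,\gamma_j'I)$ and posteriors $N(\theta,\gamma_j'I)$, $\|\theta\|=\lambda_j$. This uses $J$ events. Write $\lambda,\gamma'$ for the values at $j=\hat\jmath$. Bounding the logarithm from below by \eqref{eq:beta0} with the weights $w_i'$ gives
\[
\sum_iw_i'\langle\theta,U_i\rangle\le\frac32h+L+\frac{n\lambda^2}6(2\sigma^2+\|V\|)+\frac{\lambda^2}{2\gamma'}+\frac{n\gamma'}6(2T+\tr V).
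\]
Maximize over $\theta$, divide by $n\lambda$, and use \eqref{eq:V} and \eqref{eq:trV}:
\[
\Big\|\frac1n\sum_iw_i'U_i\Big\|\le C\sqrt{\frac\sE n}+\frac12\sqrt{\frac{T+\sE}n}+\frac{2T+\tr V}{6\sqrt{n(T+\sE)}}\le\sqrt{\frac Tn}+C\sqrt{\frac\sE n}.
\]

\emph{Step 4: conclusion.} We have
\[
\widetilde\mu(\kappa)-\mu=\frac1n\sum_iw_i'U_i+\frac hn(\kappa-\mu)+\frac1n\sum_{i\text{ not clean}}w_iY_i .
\]
Since $h\le n$, the second term has norm at most $R\sqrt{h/n}$. By Cauchy--Schwarz, the third has norm at most $\sqrt{\eps\tau}\le\sqrt{\eta\tau/n}$. Both are at most $C\sqrt{\sE/n}$, and the theorem follows.
\end{proof}

\section{General shrinkage functions}\label{sec:general}

We return to $d=1$ and the setting of \cite{CRO}. Let $w:[0,\infty)\to[0,1]$ be right-continuous and non-increasing. Assume that $c_w=\sup_ttw(t)<\infty$ and that $w(t)\ge1-t^p$ for some $p>1$. Put $\nu_q=(\E|U|^q)^{1/q}$ and
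\[
\widehat\alpha=\inf\Big\{\alpha>0:\sum_iw(\alpha|Y_i|)\le n-\eta\Big\}.
\]
Call weights $w_i\in[0,1]$ \emph{admissible} if $w_i|Y_i|\le c_w/\widehat\alpha$ for all $i$ and $\sum_i(1-w_i)\le2\eta$. The left limits $w_i=\lim_{\alpha\uparrow\widehat\alpha}w(\alpha|Y_i|)$ are always admissible. The weights $w(\widehat\alpha|Y_i|)$ of \cite{CRO} coincide with them when $w$ is continuous. For any $w$, those weights are almost surely admissible under the hypotheses of \cite[Theorem 3.1]{CRO}, because $\sum_i(1-w_i)\le\eta+1+\eps n$ by \cite[Lemma B.1]{CRO}.

\begin{theorem}\label{thm:general}
Let $\xi>0$, $R\ge0$, $L=\ln\frac4\delta$ and $\eta=L+(1+\xi)\eps n<n$. With probability at least $1-\frac34\delta$, for all $\kappa$ with $|\kappa-\mu|\le R$, all $X^\eps_{1:n}\in\sA(X_{1:n},\eps)$ and all admissible weights, $\hmu=\kappa+\frac1n\sum_iw_iY_i$ satisfies
\[
|\hmu-\mu|\le C_{w,\xi}\Big\{\inf_{1<q\le2\wedge p}\nu_q\Big(\frac Ln\Big)^{1-\frac1q}+\inf_{1<q\le p}(\nu_q+R)\Big(\frac Ln+\eps\Big)^{1-\frac1q}\Big\}.
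\]
\end{theorem}

Take $R$ to be the $(1-\delta/4)$-quantile of the error of any base estimator, which may depend on the sample. We recover the bound of \cite[Theorem 3.1]{CRO} without its term $\nu_q^{q/2}R^{1-q/2}$. The proof is in Appendix~\ref{app:proofs}.

\section{Discussion}

The strongest natural statement would be that, for $\ln(1/\delta)=o(n)$, one estimator attains $1+o(1)$ times \eqref{eq:gauss} for every $P$ with finite covariance. We have proved this bound for $r\le c\ln(1/\delta)$ and, with a different choice of level, for $r\gg\ln(1/\delta)$. For the remaining range $r\asymp\ln(1/\delta)$, we only match \eqref{eq:gauss} up to a constant factor, and we have neither a proof nor a counterexample.

We have not computed the absolute constants. We also do not claim that the coefficient $9$ of $\eps$ is optimal; the lower bound of \cite{GHP} is $4d/(d+1)$ as $\eps\to0$. Finally, our estimator requires solving the convex--concave problem \eqref{eq:saddle}, so it is more expensive than the linear-time estimator of \cite{CRO}.

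\appendix

\section{Useful lemmata}

\begin{lemma}[PAC-Bayesian inequality; see \cite{CG}]\label{lem:pac}
Let $f(\vartheta,x)$ be measurable with $\E e^{f(\vartheta,X)}\le1$ for every $\vartheta$, and let $\pi$ be a fixed probability measure. With probability at least $1-e^{-L}$, every probability measure $\rho$ for which the integral is defined satisfies
\[
\int\sum_{i=1}^nf(\vartheta,X_i)\,d\rho(\vartheta)\le\KL(\rho\|\pi)+L .
\]
\end{lemma}

\begin{proof}
By Markov's inequality, $\int e^{\sum_if(\vartheta,X_i)}d\pi\le e^L$ with probability at least $1-e^{-L}$. Apply the Donsker--Varadhan formula.
\end{proof}

\begin{lemma}[Chernoff and Bernstein bounds \cite{BLM}]\label{lem:scalar}
Let $Z_1,\dots,Z_n$ be i.i.d. Each of the following holds with probability at least $1-e^{-L}$.
\begin{enumerate}
\item[(a)] If $0\le Z_1\le b$, then $\sum_iZ_i\le2n\E Z_1+bL$.
\item[(b)] If $|Z_1-\E Z_1|\le b$, then $\sum_i(Z_i-\E Z_1)\le\sqrt{2nL\operatorname{Var}Z_1}+bL/3$.
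\end{enumerate}
\end{lemma}

\section{Technical proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:saddle}]
Let $\Phi(a,N)$ be the objective in \eqref{eq:saddle}. It is continuous, convex in $a$ and concave in $N$. The function $\phi(a)=\max_N\Phi(a,N)$ tends to $\infty$ as $a\to-\infty$. Taking $N=I/d$ shows that it also does so as $a\to\infty$, since more than $\eta$ of the $Y_i$ are nonzero.

Choose a compact interval at whose endpoints $\phi$ exceeds its minimum over that interval. The minimax theorem gives a saddle point with $a$ restricted to the interval. Its coordinate $\widehat a$ minimizes $\phi$, so it is interior, and by convexity the saddle point is unrestricted.

Stationarity in $a$ reads $\sum_iw_iu_i=\sum_i(1-w_i)=\eta$. Put $S=\sum_iw_iY_iY_i^\top$. Optimality in $N$ gives $\tr(NS)\le\tr(\widehat NS)$ for all feasible $N$, so $\tr(\widehat NS)=\|S\|=n\tau$. Hence $\eta=\tr(MS)=n\tau\tr M$.

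Finally, the saddle points form a product set. The function $\Phi(\cdot,\widehat N)$ is strictly convex, and $\Phi(\widehat a,\cdot)$ is a strictly concave function of $(u_i)_{i\le n}$. So the weights are unique.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Put
\[
D=1+t+\frac{t^2}3+\beta^2u,\qquad x=wD>0,\qquad y=\frac{3(x-1)}{x+2}\in\Big(-\frac32,3\Big),\qquad\beta_x=\frac{3x}{x+2}.
\]
Note that $D-x=(1-w)D=ux$.

\emph{Step 1: an identity.} We claim that
\begin{equation}\label{eq:identity}
D\Big[\ln D-w\Big(t-\frac{t^2}6\Big)-(1-w)\psi(\beta)\Big]=G_1+G_2+G_3+G_4,
\end{equation}
where
\begin{align*}
G_1&=D\ln D-D-Dy+e^y, & G_2&=1+\frac{y(x+1)}2-e^y,\\
G_3&=\frac{u(x+2)}2(\beta-\beta_x)^2, & G_4&=\frac{x+2}6(t-y)^2 .
\end{align*}
Indeed, direct expansion gives
\begin{align*}
G_1+G_2&=D\ln D-\Big(t+\frac{t^2}3+\beta^2u\Big)-uxy-\frac{y(x-1)}2,\\
G_3&=\beta^2u+uxy-ux\,\psi(\beta),\\
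G_4&=\frac{(x+2)t^2}6-t(x-1)+\frac{y(x-1)}2 .
\end{align*}
The sum is $D\ln D-x(t-t^2/6)-ux\,\psi(\beta)$, which is the left side of \eqref{eq:identity}.

\emph{Step 2: all four terms are nonnegative.} This is clear for $G_3$ and $G_4$. The inequality $a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$ gives $G_1\ge(\sqrt D-e^{y/2})^2$. Substituting $x=(3+2y)/(3-y)$ gives
\[
(6-2y)G_2=g(y):=6+4y+y^2-(6-2y)e^y .
\]
Here $g(0)=g'(0)=0$, and $g''(y)=2\big(1-(1-y)e^y\big)>0$ for $y\ne0$. Thus $G_2>0$ for $x\ne1$, and $G_2\sim y^4/72$ as $x\to1$.

\emph{Step 3: a lower bound on their sum.} The ratio $(e^{y/2}-\sqrt x)^2/G_2$ depends on $x$ alone and is continuous on $(0,\infty)\setminus\{1\}$. It is bounded, as the three limits show:
\begin{itemize}
\item as $x\to1$, we have $y-\ln x=O(y^2)$, so the numerator is $O(y^4)$;
\item as $x\to0$, the numerator is bounded and $G_2\to\frac14-e^{-3/2}>0$;
\item as $x\to\infty$, the numerator is asymptotic to $x$ and $G_2\sim3x/2$.
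\end{itemize}
Consequently,
\[
D(1-w)^2\le4D(1-\sqrt w)^2=4(\sqrt D-\sqrt x)^2\le C(G_1+G_2).
\]
Put $\varrho=\beta^2u/D\in[0,1)$. We have $\beta^2u\le2\beta_x^2u+2G_3$ and
\[
\frac{\beta_x^2u}D=\frac{9x}{(x+2)^2}(1-w)\le\frac98(1-w).
\]
Hence $\varrho^2\le\frac94\varrho(1-w)+2G_3/D$, which implies $\varrho^2\le\frac{81}{16}(1-w)^2+4G_3/D$. Combining these bounds with \eqref{eq:identity}, there is an absolute constant $c_*>0$ such that
\begin{equation}\label{eq:slack}
\ln D-w\Big(t-\frac{t^2}6\Big)-(1-w)\psi(\beta)\ge c_*\varrho^2 .
\end{equation}

\emph{Step 4: averaging over $\zeta$.} We have $F(t,\beta^2u)=\ln D+\E\ln(1+\varrho(\zeta-1))$. Use $\ln(1+a)\ge a-a^2/(1+a)$ and $1+\varrho(\zeta-1)\ge\min\{1,\zeta\}$. Since $\E\zeta=1$,
\[
\E\ln(1+\varrho(\zeta-1))\ge-\varrho^2\,\E\Big[(\zeta-1)^2+\frac{(\zeta-1)^2}\zeta\Big]=-\varrho^2\Big(\frac2k+\frac2{k-2}\Big).
\]
By \eqref{eq:slack}, any integer $k\ge2+4/c_*$ proves the lemma.
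\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unif}]
Let $s^2=(1+r/\eta)\sigma^2$ and $m=k+1$. Define
\[
Z=(U/s,\ 2^{-1/2})\in\R^{d+1},\qquad\Lambda=\E ZZ^\top=\operatorname{diag}(\Sigma/s^2,\ 1/2)\prec I,
\]
and define $Z_i$ from $U_i$ in the same way. Let $z=(\sqrt3/2,0,\dots,0)\in\R^m$ and $\varphi(y)=\ln(\frac14+\|y\|^2)$ for $y\in\R^m$. The Laplacian of $\varphi$ is
\[
\frac{2m}{\frac14+\|y\|^2}-\frac{4\|y\|^2}{(\frac14+\|y\|^2)^2}\ge0 ,
\]
because $m\ge2$. So $\varphi$ is subharmonic, and averaging it over an isotropic Gaussian perturbation can only increase it.

For $W\in\R^{m\times(d+1)}$, put $A(W)=2\langle z,W\E Z\rangle+\tr(W\Lambda W^\top)$ and $f(W,Z)=\varphi(z+WZ)-A(W)$. Then $\E e^{f(W,Z)}=(1+A(W))e^{-A(W)}\le1$.

Apply Lemma~\ref{lem:pac} with the prior $\pi$ under which the rows are independent $N\big(0,(2n(I-\Lambda))^{-1}\big)$. Let the posterior $\rho_W$ be the law of $W+G/\sqrt{2n}$, where $G$ has independent standard Gaussian entries. Then
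\begin{align*}
\KL(\rho_W\|\pi)&=n\tr\big(W(I-\Lambda)W^\top\big)-\frac m2\big[\tr\Lambda+\ln\det(I-\Lambda)\big],\\
n\int A\,d\rho_W&=nA(W)+\frac m2\tr\Lambda .
\end{align*}
Each $GZ_i$ is an isotropic Gaussian vector in $\R^m$. By subharmonicity, with probability at least $1-\delta$, for all $W$,
\begin{equation}\label{eq:W}
\sum_i\varphi(z+WZ_i)\le2n\langle z,W\E Z\rangle+n\|W\|_F^2-\frac m2\ln\det(I-\Lambda)+\ln\frac1\delta .
\end{equation}
By convexity, $-\ln(1-\lambda/s^2)\le(\lambda/\sigma^2)\ln(1+\eta/r)$ for $\lambda\in[0,\sigma^2]$. Summing over the eigenvalues of $\Sigma$ gives $-\frac m2\ln\det(I-\Lambda)\le\Gamma$.

Now fix $\kappa,\theta,B$, and let $H=[\,sI_d,\ \sqrt2(\mu-\kappa)\,]$. Then $HZ_i=X_i-\kappa$, $H\E Z=\mu-\kappa$ and $\|H\|^2=v_\kappa$. Let $Q$ be the $m\times d$ matrix with first row $\theta^\top/\sqrt3$ and remaining rows $k^{-1/2}g_j^\top B^{1/2}$, where $g_1,\dots,g_k$ are independent standard Gaussian vectors. Take $W=QH$ in \eqref{eq:W} and average over the $g_j$.

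Since $\frac14+(\frac{\sqrt3}2+\frac t{\sqrt3})^2=1+t+\frac{t^2}3$, the left side becomes the sum in the lemma. On the right side, $2\langle z,W\E Z\rangle=\langle\theta,\mu-\kappa\rangle$, and the average of $\|W\|_F^2$ is at most $v_\kappa(\|\theta\|^2/3+\tr B)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iter}]
Take $c$ so small that $C_0\eta/n\le\frac12$, $\eps\le\frac1{12}$ and $2^{-n}\le\delta/2$. We have $\mathbb P[\|U\|^2>256T]\le2^{-8}$. So the probability that at least $n/4$ of the $U_i$ satisfy this inequality is at most $2^n2^{-2n}\le\delta/2$. Outside this event, a set $I$ of at least $2n/3$ observed points lies within $16\sqrt T$ of $\mu$.

In each coordinate, at least $n/2$ observed points are at least as far from $\mu$ as the median is, and at least $n/6$ of them belong to $I$. Summing over coordinates gives $\frac n6\|\kappa_0-\mu\|^2\le256nT$.

Apply Theorem~\ref{thm:main} with $\delta/2$, and let $A$ be the first term on the right side of \eqref{eq:main}. The bound holds for all iterates on one event, so
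\[
\|\kappa_j-\mu\|^2\le(1+2C_0\eta/n)A+2^{-j}\|\kappa_0-\mu\|^2 .
\]
For $j=\lceil\log_2n\rceil$, the last term is at most $C\sigma^2r/n$. Finally, $6\eta=2\ln\frac1\delta+9\eps n+2\ln2$ and $r\ge1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:omega}]
Let $K(a)=\E\min\{aG^2,1\}$ with $G\sim N(0,1)$. The function $K$ is concave, increasing and $1$-Lipschitz, with $K(0)=0$ and $c_1:=K'(2)\in(0,1]$. For $x\in\R^d$, write $a=\gamma\|x\|^2$ and $u=x^\top Mx$. Define
\[
g(\vartheta,x)=\begin{cases}\min\{\langle\vartheta,x\rangle^2,1\}-K(a),&a\le1,\\ 1,&a>1.\end{cases}
\]
Since $|g|\le1$, we have $e^g\le1+g+g^2$. So Lemma~\ref{lem:pac} applies to $f(\vartheta,x)=g(\vartheta,x)-\E[g(\vartheta,U)+g(\vartheta,U)^2]$. Use $\pi=N(0,\gamma I)$ and $\rho=N(0,\gamma I+M)$, for which $\KL(\rho\|\pi)\le\tr M/(2\gamma)$.

Under $\rho$, $\langle\vartheta,x\rangle\sim N(0,a+u)$. For $a\le1$ it follows that
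\begin{gather*}
c_1\min\{u,1\}\le\int g\,d\rho=K(a+u)-K(a)\le u,\\
\int g^2d\rho\le\min\{3(a+u)^2,1\}+a^2\le7a^2+6u .
\end{gather*}
Hence, for every $x$, we have $\int g\,d\rho\ge c_1\min\{u,1\}$ and $\int(g+g^2)\,d\rho\le7u+7\min\{a,1\}^2$. Therefore
\[
c_1\sum_i\min\{U_i^\top MU_i,1\}\le7n\sigma^2\tr M+7n\Omega(\gamma)+\frac{\tr M}{2\gamma}+L .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Constants in this proof may depend on $c_w$ and $\xi$. Choose $q_1$ and $q$ that attain the first and second infimum within a factor $2$. Put $a=L+\xi\eps n$, so that $\eta=a+\eps n$ and $a\ge\eta\xi/(1+\xi)$. Let $\omega=a/(e^4n)$, and let $b\ge0$ be minimal with $\mathbb P[|U|>b]\le\omega$. Markov's inequality gives $b\le\nu_s\omega^{-1/s}$ for every $s>1$.

Write $\overline U_i=U_i\mathbf 1_{|U_i|\le b}$ and $N=\#\{i:|U_i|>b\}$. Each of the following holds with probability at least $1-\delta/4$:
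\begin{enumerate}
\item[(i)] $N\le a/2$. This follows from $\E e^{4N}\le e^a$ and $L\le a$.
\item[(ii)] $\sum_i|\overline U_i|^q\le2n\nu_q^q+b^qL\le(2+e^4)n\nu_q^q$, by Lemma~\ref{lem:scalar}(a).
\item[(iii)] $|\sum_i(\overline U_i-\E\overline U_1)|\le Cn\nu_{q_1}(L/n)^{1-1/q_1}$. Apply Lemma~\ref{lem:scalar}(b) to both tails with $2L$ in place of $L$, using $\operatorname{Var}\overline U_1\le\nu_{q_1}^{q_1}b^{2-q_1}$ and $b\le\nu_{q_1}(e^4n/L)^{1/q_1}$.
\end{enumerate}
Let $I$ be the set of clean indices with $|U_i|\le b$. By (i), $|I^c|\le\eta-a/2$. By (ii),
\[
S:=\Big(\sum_{i\in I}|Y_i|^q\Big)^{1/q}\le Cn^{1/q}(\nu_q+R).
\]
If $\widehat\alpha<\infty$, right-continuity gives $\sum_i(1-w(\widehat\alpha|Y_i|))\ge\eta$. Since $1-w(t)\le\min\{t^p,1\}\le t^q$, this implies $a/2\le\widehat\alpha^qS^q$. So in all cases $1/\widehat\alpha\le(2/a)^{1/q}S$. Now write
\[
n(\hmu-\mu)=\sum_{i\notin I}(w_iY_i+\kappa-\mu)-\sum_{i\in I}(1-w_i)Y_i+\sum_{i\in I}U_i .
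\]
In absolute value, the first sum is at most $\eta(c_w/\widehat\alpha+R)$. By H\"older's inequality, the second is at most $(2\eta)^{1-1/q}S$. The third differs from $\sum_i(\overline U_i-\E\overline U_1)$ by at most
\[
\eps nb+n|\E\overline U_1|\le\eps n\nu_q\omega^{-1/q}+n\nu_q\omega^{1-1/q}.
\]
Each of these three bounds is at most $Cn(\nu_q+R)(\eta/n)^{1-1/q}$. Adding (iii) and using $\eta/n\le(1+\xi)(L/n+\eps)$ completes the proof.
\end{proof}

\end{document}
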